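\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Prob}{\mathop{\rm Prob}}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\G}{{\bf G}}
\begin{document}
\begin{center}
{\large\bf Decay of Translational Order in Pinned Vortex Lattices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Pinning is expected to make the translational correlations of the Abrikosov
lattice decay as $r^{-\eta}$. Approximate theories that exclude dislocations
give values of $\eta$ between $1$ and $1.16$ in three dimensions. For the
standard coarse-grained model with Gaussian point disorder we prove that the
mean-square translational order parameter of a region of size $L$ is at most
of order $1/L$, so that $\eta\geq1$. The result holds at every temperature and
every nonzero disorder strength, with or without dislocations. Earlier
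rigorous bounds decayed no faster than $L^{-1/10}$. The bound sets in at the
Larkin length, where it is sharp up to a constant. For thin films and for
columnar pins we obtain $\eta\geq2$.
\end{abstract}

\section{INTRODUCTION}

How much crystalline order a lattice of flux lines retains in an impure
superconductor is one of the oldest questions about the mixed state.
Larkin~\cite{Larkin} found that arbitrarily weak pinning removes the
long-range translational order. Imry and Ma~\cite{ImryMa} traced the analogous
effect in magnets to a competition between elastic and random energies, which
the disorder wins below four dimensions. Neither argument determines the
correlations beyond the length $L_c$ at which order is first lost.

In their lectures on vortex states, Huse and Radzihovsky~\cite{HR} described
two possibilities for this regime. In the vortex glass, dislocations
proliferate. In the topological glass, now called the Bragg glass, they are
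absent on large scales and displacements grow only logarithmically. The
correlations at a reciprocal lattice vector $\G$ then decay as a power,
\begin{equation}\label{CG}
C_\G(r)=\overline{\av{e^{i\G\cdot(u_r-u_0)}}}\sim r^{-\eta}\;,
\end{equation}
where brackets and overbars denote thermal and disorder averages. They left
open whether this phase is stable against dislocations. Its stability has
since been supported by simulations~\cite{GingrasHuse}, scaling
arguments~\cite{Fisher} and neutron scattering~\cite{Klein}.

The exponent $\eta$ is known only from approximate treatments of the
dislocation-free medium~\cite{Nattermann,GL,EBN}. For the smallest $\G$ in
$d=3$, the replica variational method gives $\eta=1$. The functional
renormalization group, to first order in $4-d$, gives $\pi^2/9$ for a scalar
displacement~\cite{GL} and $1.14$--$1.16$ for the triangular
lattice~\cite{EBN}. Within the same expansion Feldman~\cite{Feldman} obtained
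$\eta\geq4-d$ by combining power-law scaling with the Schwartz--Soffer
inequality~\cite{SS}.

Much less has been proved. Aizenman and Wehr~\cite{AW} established the absence
of long-range order in random-field models with a continuous symmetry for
$d\leq4$, without a rate. Dario, Harel and Peled~\cite{DHP} showed that in
$d=3$ the mean magnitude of the order parameter of a cube of side $L$ is
$O(L^{-1/10})$, uniformly in the boundary conditions~\cite{signed}. Okuyama,
Ohzeki and Nishimori~\cite{OON} recently extended this to XY models with
arbitrary bond phases, and deduced a bound $O(L^{-1/20})$ on the mean square.
The mean square is the quantity measured by scattering, and by Eq.~(\ref{CG})
it should scale as $L^{-\eta}$. To our knowledge these are the best rigorous
results, and their exponents are at least ten times smaller than the predicted
ones.

In this paper we prove that the mean square is $O(L^{-1})$. We assume neither
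scaling nor the absence of dislocations, so the bound applies to the
topological glass, the vortex glass and the vortex liquid alike. As in
Refs.~\cite{AW,DHP}, we compare slow twists with changes of the random field
and use convexity of the free energy. The new step is to twist many regions at
once and to use convexity jointly in all the twists and all the fields. The
resulting probability estimate is exponentially small in the number of
regions, and can be iterated over length scales with no loss in the exponent.

Section 2 defines the model and states the bound. In Sec.~3 we show that well
separated regions of a given size are unlikely to be in phase, and in Sec.~4
we iterate this result and include thermal fluctuations. Section 5 gives the
consequences for Bragg peaks, the Larkin length, films and columnar pins, and
boundary effects, and compares each with earlier work.

\section{THE PINNED VORTEX LATTICE}

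\subsection{Coarse-grained model}

We divide a finite sample into unit cells, labeled by the sites $x$ of a part
of $\mathbb{Z}^d$ or of a periodic lattice, with $d=2$ or $3$. The vortex
displacement in cell $x$ is $u_x$, and the local translational order parameter
is $\rho_x=\rho(u_x)=e^{i\G\cdot u_x}$. For real $s$ we abbreviate
$u+s\G/|\G|^2$ by $u+s$, so that
\begin{equation}\label{rho}
\rho(u+s)=e^{is}\rho(u)\;,\qquad|\rho(u)|\leq1\;.
\end{equation}
Expanding the vortex density in harmonics and dropping rapidly oscillating
terms leads to the standard Hamiltonian~\cite{GL,EBN}, which we take as our
starting point:
\begin{equation}\label{H}
H=H_0(u)+\sum_{x\in\Omega}V_x(u_x)\;,\qquad
V_x(u)=-h\re[\zeta_x^*\rho(u)]+V'_x(u)\;.
\end{equation}
Here $\Omega$ is the bulk of the sample, $h>0$ is the strength of the pinning
at wavevector $\G$, and $V'_x$ contains the other harmonics. All remaining
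terms, including boundary terms, are in $H_0$. We set $k_B=1$, take
$e^{-H_0/T}$ to be integrable, and make two assumptions.

The first concerns the disorder. Each $\zeta_x$ is a standard complex
Gaussian, meaning that its real and imaginary parts are independent with zero
mean and unit variance. Each $V'_x$ is a bounded random function whose
distribution is unchanged by $u\to u+s$. The $\zeta_x$, the $V'_x$ and $H_0$,
which may itself be random, are mutually independent.

The second is that the stiffness is bounded from above. For every
configuration $u$ and all real $\alpha_x$ vanishing outside $\Omega$,
\begin{equation}\label{stiff}
\frac{d^2}{ds^2}H_0(u+s\alpha)\leq J\sum_{\av{xy}}(\alpha_x-\alpha_y)^2\;,
\end{equation}
where the sum is over nearest neighbors. Harmonic elasticity satisfies
Eq.~(\ref{stiff}), with $J$ set by the largest modulus. Random stresses are
linear in $u$ and do not affect it. It also holds for short-range energies
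that are smooth periodic functions of the displacement differences. These
allow dislocations, as in the random-field XY model of
Ref.~\cite{GingrasHuse}. Finally, if dislocations are separate variables that
are summed over to produce $H_0$, the sum only subtracts a variance from the
averaged second derivative. Thus Eq.~(\ref{stiff}) holds for any core energy.

Of the nature of $u_x$ we will use only Eq.~(\ref{rho}) and the fact that the
shifts $u_x\to u_x+\alpha_x$ preserve the integration measure. The
displacements may therefore be unbounded or be identified modulo lattice
vectors. The random-field $O(n)$ models with $n\geq2$ are included as well,
with $\rho=S^1+iS^2$ and the shift a rotation of these two spin components.

\subsection{Bound on the translational order}

By a {\it block} $B$ of size $L\geq1$ we mean the sites in a half-open cube of
side $L$, aligned with the axes, such that all sites of the concentric cube of
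side $3L$ lie in $\Omega$. On a periodic lattice we also require the period to
be at least $4L$. The size need not be an integer, and $B$ has at most
$(2L)^d$ sites. The order parameter of the block is
\begin{equation}\label{mB}
m_B=L^{-d}\sum_{x\in B}w_x\rho_x\;,
\end{equation}
where the $w_x$ are arbitrary nonrandom complex weights with $|w_x|\leq1$.

Changing the phase of $m_B$ should cost an elastic energy of order $JL^{d-2}$,
and can gain a pinning energy of order $hL^{d/2}|m_B|$. This suggests
$|m_B|\lesssim(J/h)L^{-(4-d)/2}$. The estimate ignores the stresses already
present in the pinned state, the dependence of that state on the disorder, and
rare well-ordered samples. We will show that it is nevertheless correct in
$d=3$, and correct up to an arbitrarily small power of $L$ in $d=2$.

Define
\begin{equation}\label{gamma}
g=\max(1,J/h)\;,\qquad
\gamma=\begin{cases}1/2&\text{for }d=3\;,\\
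\text{any number in }(0,1)&\text{for }d=2\;.\end{cases}
\end{equation}
Our main result is the following. {\it There are positive constants $C$, $c$
and $\beta$, depending only on $d$ and $\gamma$, such that for every model of
Sec.~2.1, every $T>0$, every block and choice of weights, and all $y>0$,}
\begin{equation}\label{tail}
\Prob\left[\,|\av{m_B}|\geq y\,gL^{-\gamma}\right]\leq Ce^{-cy^\beta}\;,
\end{equation}
{\it and}
\begin{equation}\label{main}
\overline{\av{|m_B|^2}}\leq C\,g\,(g+T/h)\,L^{-2\gamma}\;.
\end{equation}
{\it In three dimensions one can take $\beta=1/5$.}

Below, $C$ and $c$ always denote constants of this kind. Their values may
change from one equation to the next.

\section{LOSS OF COHERENCE ON A SINGLE SCALE}

Consider $N$ blocks $B_1,\ldots,B_N$ of size $\ell$, whose cubes are at least
$3\ell$ apart in the maximum norm, and call their order parameters $m_j$. In
this section we prove that, for $0<\delta\leq1$,
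\begin{equation}\label{step}
\Prob\Big[\max_j|\av{m_j}|\leq\mu\ \text{ and }\
\Big|\frac1N\sum_j\av{m_j}\Big|\geq\delta\mu\Big]\leq6e^{-\delta^2N/300}\;,
\end{equation}
provided that
\begin{equation}\label{cond}
\mu\geq C_1\,\delta^{-5}\,(J/h)\,\ell^{-(4-d)/2}\;.
\end{equation}
The constant $C_1\geq2^d$ depends only on $d$. Equation~(\ref{step}) has the
form that would follow if the phases of the blocks were independent, although
no independence is assumed.

\subsection{Twists and random fields}

We first attach a twist to each block. Let $\chi_j(x)=\max(0,1-d_j(x)/\ell)$,
where $d_j(x)$ is the maximum-norm distance from $x$ to the $j$-th cube. Then
$\chi_j=1$ on $B_j$, its support lies in $\Omega$ and has at most $(4\ell)^d$
sites, and it changes by at most $1/\ell$ across a bond. No bond touches two
of the supports. For $\alpha\in\mathbb{R}^N$ the twist
$\alpha_x=\sum_j\alpha_j\chi_j(x)$ therefore satisfies
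\begin{equation}\label{A}
J\sum_{\av{xy}}(\alpha_x-\alpha_y)^2\leq A|\alpha|^2\;,\qquad
A=2d\,4^dJ\ell^{d-2}\;,
\end{equation}
where $|\alpha|^2=\sum_j\alpha_j^2$.

Next we separate the part of the disorder that couples to $m_j$. Let
$v_j(x)=(2\ell)^{-d/2}w_x^*$ on $B_j$ and $v_j(x)=0$ elsewhere, so that
$|v_j|^2=\sum_x|v_j(x)|^2\leq1$. With auxiliary independent standard complex
Gaussians $\zeta'_j$, put
\begin{equation}\label{split}
t_j=\sum_xv_j^*(x)\zeta_x+\sqrt{1-|v_j|^2}\;\zeta'_j\;,\qquad
\zeta_x=\zeta^\perp_x+\sum_jt_jv_j(x)\;.
\end{equation}
The $t_j$ are independent standard complex Gaussians. They are uncorrelated
with $\zeta^\perp$, and hence independent of it. They enter $H$ only through
the term $-h(\ell/2)^{d/2}\sum_j\re(t_j^*m_j)$.

Holding $\zeta^\perp$, $V'$ and $H_0$ fixed, we define minus the free energy
of the twisted system,
\begin{equation}\label{Phi}
\Phi(\alpha,t)=T\ln\int du\,
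\exp\Big\{-\frac1T\Big[H_0(u+\alpha)+\sum_{x\in\Omega}V_x(u_x)\Big]\Big\}\;.
\end{equation}
We identify $\mathbb{C}^N$ with $\mathbb{R}^{2N}$. The gradient
$M=\nabla_t\Phi$ has components
\begin{equation}\label{M}
M_j(\alpha,t)=h(\ell/2)^{d/2}\av{m_j}_{\alpha,t}\;.
\end{equation}

We need three properties of $\Phi$. First,
\begin{equation}\label{W}
W(\alpha,t)=\Phi(\alpha,t)+\tfrac12A|\alpha|^2
\end{equation}
is {\it jointly} convex in $(\alpha,t)$. Indeed, by Eqs.~(\ref{stiff}) and
(\ref{A}), $\frac12A|\alpha|^2-H_0(u+\alpha)$ is convex in $\alpha$ for every
$u$. The pinning energy is affine in $t$ and independent of $\alpha$. The
logarithm of an integral of exponentials of convex functions is convex, by
H\"older's inequality.

Second, the change of variables $u'=u+\alpha$ turns the energy in
Eq.~(\ref{Phi}) into $H_0(u')+\sum_xV_x(u'_x-\alpha_x)$. Hence $\Phi$ differs
from $T\ln\int e^{-H_0/T}$ by at most $\sum_x\sup|V_x|$. For $t$ in a bounded
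set it is therefore bounded uniformly in $\alpha$.

Third, the shifted potentials $V_x(\,\cdot-\alpha_x)$ have the same joint
distribution as the $V_x$, and are still independent of $H_0$. This is the
statistical tilt symmetry~\cite{tilt}. Since $m_j(u')=e^{i\alpha_j}m_j(u)$,
for each fixed $\alpha$ the vector with components
$e^{i\alpha_j}M_j(\alpha,t)$ has the same distribution, over all the
disorder, as $M(0,t)$.

Now set $b=h(\ell/2)^{d/2}\mu$ and
\begin{equation}\label{event}
{\cal A}=\Big\{(\alpha,t):\ |M|\leq b\sqrt N\;,\quad
\Big|\sum_je^{i\alpha_j}M_j\Big|\geq\delta bN\Big\}\;.
\end{equation}
Let $P_R$ be the distribution in which $\alpha$ is uniform on $[-R,R]^N$ and
$t$ is an independent standard Gaussian. By the third property, the left side
of Eq.~(\ref{step}) is at most $\overline{P_R({\cal A})}$ for every $R$. In
the next subsection we use the first two properties to show that
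\begin{equation}\label{convex}
\limsup_{R\to\infty}P_R({\cal A})\leq6e^{-\delta^2N/300}
\qquad\text{if}\qquad b\geq5\times10^7A\,\delta^{-5}\;.
\end{equation}
The condition on $b$ is Eq.~(\ref{cond}), with
$C_1=10^8\,d\,4^d\,2^{d/2}$. Since $P_R\leq1$, Fatou's lemma then gives
Eq.~(\ref{step}).

\subsection{Consequence of joint convexity}

For the blocks to remain in phase as $\alpha$ varies, each $M_j$ must turn
like $e^{-i\alpha_j}$. When $b\gg A$, the gradient of the convex function $W$
cannot do this on a large set. To prove it we use the parametrization of Minty
and Moreau~\cite{Minty}, in which a point is labeled by its position plus its
gradient.

Let $\epsilon=\delta^2/2000$, write $X=(\alpha,t)$, and introduce the norm
\begin{equation}\label{norm}
\|X\|^2=\left(A|\alpha|^2+b|t|^2\right)/\epsilon\;.
\end{equation}
Being convex, $W$ is differentiable almost everywhere. At such points we add
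to $X$ the gradient of $W$ in this norm, obtaining
\begin{equation}\label{Z}
Z(X)=\Big((1+\epsilon)\alpha+\frac\epsilon A\nabla_\alpha\Phi\;,\;\;
t+\frac\epsilon bM\Big)\;.
\end{equation}
Given any point $Z_0$, let $X_0$ be the unique minimizer of
$W(X)+\frac12\|X-Z_0\|^2$, and let $M_0=M(X_0)$. Then $Z_0-X_0$ is a
subgradient of $W$ at $X_0$ in the norm (\ref{norm}), with $t$-component
$\epsilon M_0/b$. Thus $Z(X)-Z_0$ is the sum of $X-X_0$ and a difference of
subgradients. These two vectors have a nonnegative inner product, by
convexity, so
\begin{equation}\label{expand}
\|Z(X)-Z_0\|^2\geq\|X-X_0\|^2+\frac\epsilon b\,|M-M_0|^2\;.
\end{equation}
Let $\varphi(X)$ be the normalized Gaussian density proportional to
$\exp(-\|X\|^2/2\epsilon b)$. Its variance is $\epsilon^2$ in each real
component of $t$, and
\begin{equation}\label{variance}
\sigma^2=\epsilon^2b/A\geq12/\delta
\end{equation}
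in each component of $\alpha$. In terms of $\varphi$, Eq.~(\ref{expand}) reads
\begin{equation}\label{kernel}
\varphi(Z(X)-Z_0)\leq\varphi(X-X_0)\,e^{-|M-M_0|^2/2b^2}\;.
\end{equation}

We next bound the density $p_R$ of $P_R$ by a superposition of these
Gaussians. Since the mean of $e^{|t|^2/4}$ is $2^N$, the probability that
$|t|>3\sqrt N$ is at most $2^Ne^{-9N/4}\leq e^{-N}$. Let ${\cal A}'$ be the
part of ${\cal A}$ with $|t|\leq3\sqrt N$. For such $t$ we have
$|\Phi|\leq D$, with $D$ independent of $\alpha$ and $R$. Convexity of $W$,
applied to the steps $\alpha_j\to\alpha_j\pm1$, then gives
$|\partial\Phi/\partial\alpha_j|\leq2D+A/2$. This is all we need to know about
the stresses in the pinned state.

Let $q$ be the product of the uniform density on the cube
$[-(1+2\epsilon)R,(1+2\epsilon)R]^N$ and the centered Gaussian density of
variance $1-\epsilon^2$ in each real component of $t$. The $t$-factor of the
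convolution $q*\varphi$ is the standard Gaussian density $\Gamma$. For
$X\in{\cal A}'$ with $\alpha\in[-R,R]^N$, the $\alpha$-component of $Z(X)$
lies inside the larger cube, at a distance at least $\epsilon R-O(1)$ from its
faces. The $\alpha$-factor of $q*\varphi$ at that point is therefore
$(1-o(1))[2(1+2\epsilon)R]^{-N}$, uniformly as $R\to\infty$. Also, on
${\cal A}'$,
\begin{equation}
\Gamma(t)\leq\Gamma(t+\epsilon M/b)\,e^{3\epsilon N+\epsilon^2N/2}\;.
\end{equation}
It follows that, for all sufficiently large $R$,
\begin{equation}\label{mixture}
p_R(X)\leq e^{6\epsilon N}\int dZ_0\,q(Z_0)\,\varphi(Z(X)-Z_0)
\qquad\text{on }{\cal A}'\;.
\end{equation}
Integrating over ${\cal A}'$ and using Eq.~(\ref{kernel}), we obtain
\begin{equation}\label{sup}
P_R({\cal A}')\leq e^{6\epsilon N}\sup_{X_0}\int_{{\cal A}'}dX\,
\varphi(X-X_0)\,e^{-|M(X)-M_0|^2/2b^2}\;.
\end{equation}

In this integral $M$ is held near the fixed vector $M_0$, while the twists are
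independent and broadly distributed. The region where
$|M-M_0|\geq\delta b\sqrt N/2$ contributes at most $e^{-\delta^2N/8}$. At any
other point of ${\cal A}'$, the triangle and Schwarz inequalities give
\begin{equation}\label{frozen}
|M_0|\leq\tfrac32b\sqrt N\;,\qquad|Y|\geq\tfrac12\delta bN\;,\qquad
\text{where }\ Y=\sum_je^{i\alpha_j}M_{0j}\;.
\end{equation}
If there is no such point we are done, so we assume the first of these
inequalities and estimate the probability of the second.

Under the density $\varphi(X-X_0)$, the mean of $e^{i\alpha_j}$ has modulus
$e^{-\sigma^2/2}\leq2/\sigma^2\leq\delta/6$. The mean of $Y$ thus has modulus
at most $\delta bN/4$. For Eq.~(\ref{frozen}) to hold, the real or imaginary
part of $Y$ must then deviate from its mean by at least
$\lambda=\delta bN/(4\sqrt2)$. Hoeffding's inequality~\cite{Hoeffding} states
that a sum of independent real terms, bounded in modulus by $a_j$, deviates
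from its mean by $\lambda$ or more with probability at most
$2\exp(-\lambda^2/2\sum_ja_j^2)$. With $a_j=|M_{0j}|$, the two parts together
contribute at most $4e^{-\delta^2N/144}$. Altogether,
\begin{equation}
P_R({\cal A})\leq e^{-N}+5e^{0.003\,\delta^2N}e^{-\delta^2N/144}
\leq6e^{-\delta^2N/300}\;.
\end{equation}
This proves Eq.~(\ref{convex}), and with it Eq.~(\ref{step}).

\section{DECAY AT LONG DISTANCES}

\subsection{Iteration over scales}

Divide a block into $K^d$ smaller ones. With random phases its order parameter
would be smaller than theirs by a factor $K^{-d/2}$, whereas Eq.~(\ref{tail})
asks only for a factor $K^{-\gamma}$. Since $\gamma<d/2$, an unusually well
ordered block must either contain a still more unusual sub-block or violate
the near-randomness expressed by Eq.~(\ref{step}). To make this precise,
define
\begin{equation}\label{exponents}
\omega=(d-2\gamma)/4\;,\qquad\nu=5(\gamma+\omega)\;,\qquad
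\beta=2\omega/\nu\;.
\end{equation}
In $d=3$ these equal $1/2$, $5$ and $1/5$. Let $P(L,y)$ be the supremum of the
probability in Eq.~(\ref{tail}) over all blocks of size $L$ and all weights,
for the given model and temperature.

Take $y\geq y_0$, where $y_0$ is a large constant depending only on $d$ and
$\gamma$. Let $K$ be the largest multiple of $4$ with $C_1K^\nu\leq y$. For
$y_0$ large enough,
\begin{equation}\label{K}
K\geq\tfrac12(y/C_1)^{1/\nu}\geq4\;.
\end{equation}
Because $|m_B|\leq2^d$ and $g\geq1$, we have $P(L,y)=0$ unless
$y\leq2^dL^\gamma$. In the latter case
$K^\gamma\leq K^\nu\leq y/C_1\leq L^\gamma$. Hence either $P(L,y)=0$ or
$\ell=L/K\geq1$.

Suppose $\ell\geq1$. We cut $B$ into $K^d$ blocks of size $\ell$, and sort
them into $4^d$ classes according to their $d$ position indices modulo $4$.
Each class has $N=(K/4)^d$ members, separated as required in Sec.~3, and $m_B$
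is the mean of the $4^d$ class averages. Choose
\begin{equation}
\mu=yK^\omega g\,\ell^{-\gamma}\;,\qquad\delta=K^{-\gamma-\omega}\;,
\end{equation}
so that $\delta\mu=ygL^{-\gamma}$ and $\delta^2N=4^{-d}K^{2\omega}$. Condition
(\ref{cond}) holds, since $y\geq C_1K^\nu=C_1\delta^{-5}$, $\ell\geq1$ and
$\gamma\leq(4-d)/2$.

If $|\av{m_B}|\geq\delta\mu$, then either some sub-block has
$|\av{m_j}|>\mu$, or the event in Eq.~(\ref{step}) occurs for some class.
Therefore
\begin{equation}\label{recursion}
P(L,y)\leq K^dP(L/K,\,yK^\omega)+6\cdot4^de^{-2c_0y^\beta}\;.
\end{equation}
Here we have used Eq.~(\ref{K}) to choose $c_0>0$, depending only on $d$ and
$\gamma$ and not on $y_0$, such that $4^{-d}K^{2\omega}/300\geq2c_0y^\beta$.

Since $K$ grows as a power of $y$, we can fix $y_0$ so that, for all
$y\geq y_0$,
\begin{equation}\label{y0}
K^{\omega\beta}\geq2\;,\qquad K^d+6\cdot4^d\leq e^{c_0y^\beta}\;.
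\end{equation}
We claim that $P(L,y)\leq e^{-c_0y^\beta}$ for all $L$ and all $y\geq y_0$.
For $L<4$ we have $K>L$, and so $P(L,y)=0$. Suppose the claim holds for
$L<4^k$, and let $L<4^{k+1}$. If $P(L,y)\neq0$ then $1\leq L/K<4^k$, and
Eqs.~(\ref{recursion}) and (\ref{y0}) give
\begin{equation}
P(L,y)\leq(K^d+6\cdot4^d)\,e^{-2c_0y^\beta}\leq e^{-c_0y^\beta}\;.
\end{equation}
This completes the induction. Values $y<y_0$ are covered by taking
$C=e^{c_0y_0^\beta}$, which proves Eq.~(\ref{tail}). Integrating over $y$, we
find in particular
\begin{equation}\label{second}
\overline{|\av{m_B}|^2}\leq Cg^2L^{-2\gamma}\;.
\end{equation}
The higher moments of $|\av{m_B}|$ are bounded on the same scale
$gL^{-\gamma}$.

\subsection{Thermal fluctuations}

Equation~(\ref{second}) controls the frozen part of the order parameter. For
the fluctuating part we apply Eq.~(\ref{split}) to the single block $B$, with
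no twist. The divergence of $\av{m_B}$ with respect to the two real components
of $t$ is $h(L/2)^{d/2}/T$ times the thermal variance of $m_B$. A Gaussian
integration by parts therefore gives
\begin{equation}\label{thermal}
\frac{h(L/2)^{d/2}}{T}\;\overline{\av{|m_B-\av{m_B}|^2}}
=\overline{\re\,(t^*\av{m_B})}
\leq\Big(2\,\overline{|\av{m_B}|^2}\Big)^{1/2}\;.
\end{equation}
By Eq.~(\ref{second}), the mean thermal variance is at most
$Cg(T/h)L^{-d/2-\gamma}$. Since $d/2>\gamma$, adding this to
Eq.~(\ref{second}) proves Eq.~(\ref{main}).

The bounds extend to ground states whenever the free energy tends to the
ground-state energy as $T\to0$, as it does for the XY and harmonic models.
Both energies are concave in $\zeta$, so their gradients converge wherever the
limit is differentiable, that is, for almost every $\zeta$. At such $\zeta$,
each $\av{\rho_x}$ converges to its ground-state value, and Fatou's lemma
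applies.

\section{CONSEQUENCES FOR THE VORTEX PHASES}

\subsection{Bragg peaks}

Consider periodic samples with statistically homogeneous disorder, and any
infinite-volume limit of $C_\G(r)$. This limit is positive definite, and so is
the Fourier transform of a probability measure $S_\G(dk)$ on the Brillouin
zone. The measure gives the scattering intensity at wavevector $\G+k$.

For integer $L$ and $w_x=e^{-ik_0\cdot x}$, the left side of Eq.~(\ref{main})
is the integral against $S_\G$ of
\begin{equation}
\prod_{i=1}^d\left[\frac{\sin\left(L(k-k_0)_i/2\right)}
{L\sin\left((k-k_0)_i/2\right)}\right]^2\;.
\end{equation}
This function is bounded below by a positive constant for $|k-k_0|\leq1/L$.
In three dimensions we conclude that
\begin{equation}\label{peak}
\int_{|k-k_0|\leq Q}S_\G(dk)\leq C\,g\,(g+T/h)\,Q
\end{equation}
for every $k_0$ and $0<Q\leq1$. The intensity collected near a Bragg spot thus
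vanishes at least linearly with the radius of the window. A power law
(\ref{CG}), or a peak of the form $|k|^{\eta-3}$, must have
\begin{equation}\label{eta}
\eta\geq1\;.
\end{equation}
The variational result saturates this inequality, and the
renormalization-group values~\cite{GL,EBN} exceed it by 10 to 16 percent.

A periodic sample of side $L\geq4$ is the union of $4^d$ blocks, so
Eq.~(\ref{main}) also bounds the order parameter of the whole sample. The XY
models of Ref.~\cite{OON} satisfy Eq.~(\ref{stiff}) for all bond phases. For
them our result replaces $L^{-1/20}$ by $L^{-1}$ in $d=3$.

\subsection{Larkin length}

For $d=3$ and $h\leq J$, Eq.~(\ref{second}) implies
\begin{equation}\label{upper}
\overline{|\av{m_B}|}\leq C\,(L_c/L)^{1/2}\;,\qquad L_c=(J/h)^2\;.
\end{equation}
This $L_c$ is the length given by the estimates of
Refs.~\cite{Larkin,ImryMa}. A matching lower bound is available for the
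dislocation-free scalar model, with $H_0=\frac J2\sum_{\av{xy}}(u_x-u_y)^2$,
$\rho=e^{iu}$ and $V'=0$.

Dembin, Elboim, Hadas and Peled~\cite{DEHP} consider the ground state of this
$H_0$ plus $h$ times a random potential, in a cube of side $O(L)$ with zero
boundary values. They assume that minimizers exist, that the distribution of
the potential is invariant under site-dependent shifts, and that the disorder
on any $n$ sites, with the rest held fixed, produces sub-Gaussian fluctuations
of the ground-state energy on the scale $h\sqrt n$. In $d=3$ they prove that
$\overline{|u_x|}\leq C(h/J)^{1/2}L^{1/4}$. In our case the first two
assumptions are immediate. The third follows from Gaussian concentration,
because the energy is a Lipschitz function of those $\zeta_x$ with constant
$h\sqrt n$.

For a central block of integer size $L$ with $w_x=1$, the inequality
$\cos u\geq1-|u|$ then gives, at $T=0$,
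\begin{equation}\label{both}
1-C\,(L/L_c)^{1/4}\leq\overline{|m_B|}\leq C\,(L_c/L)^{1/2}\;.
\end{equation}
The length at which this model loses translational order is therefore $L_c$,
up to constant factors, as $h/J\to0$. It also follows that Eq.~(\ref{tail})
cannot hold in $d=3$ with any $\gamma>1/2$, since order would then be lost at
$L\sim g^{1/\gamma}\ll L_c$. This does not preclude a faster decay at fixed
$h$ for $L\gg L_c$.

\subsection{Thin films and columnar pins}

For a thin film, Eq.~(\ref{main}) holds with every $\gamma<1$, so that
\begin{equation}\label{eta2}
\eta\geq2\;.
\end{equation}
A Bragg peak diverging as a power of $1/|k|$ is thus impossible at any
temperature, even if dislocations are forbidden. The renormalization-group
theory of Cardy and Ostlund~\cite{CO} gives $\eta=2$ at the glass temperature
of the dislocation-free film, so we expect Eq.~(\ref{eta2}) to be optimal.

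The same bound applies to a bulk sample of $n$ layers whose pinning potential
is independent of $z$, as it is for columnar defects parallel to the field.
Let $x$ label a column of cells, let the shift move this column rigidly, and
take $\rho_x=n^{-1}\sum_ze^{i\G\cdot u_{x,z}}$. The assumptions of Sec.~2.1
then hold with $d=2$, $J\to nJ$ and $h\to nh$, which leaves $g$ unchanged.
Hence Eq.~(\ref{eta2}) holds for scattering in the plane $k_z=0$, with
constants independent of the thickness. A Bose glass described by this model
cannot have power-law divergent Bragg peaks in that plane.

\subsection{Arbitrary boundary conditions}

So far the boundary conditions have been independent of the bulk disorder. We
now allow them to be chosen sample by sample so as to maximize the order, as
in Refs.~\cite{DHP,OON}. Consider a nearest-neighbor XY or $O(n)$ model with
couplings of magnitude at most $J$, in a cube of side $L$. Let $m$ be the
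average of $\rho_x$ over the cube. A boundary condition $\tau$ changes the
energy of any configuration by at most $2dJL^{d-1}$ relative to free
boundaries.

Add to $H$ a uniform field term $-fL^d\re(z^*m)$, with $f>0$ and
$z\in\{\pm1,\pm i\}$, and let $\Phi(f)$ be minus the free energy. Convexity in
$f$ gives
\begin{eqnarray}
fL^d\re(z^*\av m_\tau)&\leq&\Phi_\tau(f)-\Phi_\tau(0)\nonumber\\
&\leq&\Phi_{\rm free}(f)-\Phi_{\rm free}(0)+4dJL^{d-1}\nonumber\\
&\leq&fL^d\,|\av m_{{\rm free},f}|+4dJL^{d-1}\;.\label{boundary}
\end{eqnarray}
The last expression does not depend on $\tau$.

Choose $\ell=L^{1/2}$ and $f=h\ell^{-d/2}$. Apart from a boundary layer
containing a fraction $O(\ell/L)$ of the sites, the cube can be tiled by
blocks of size $\ell$. For each block we take $\Omega$ to be its concentric
cube of side $3\ell$, and absorb all fields outside $\Omega$ into $H_0$.
Inside $\Omega$ the uniform field shifts each $\zeta_x$ by $fz/h$, a shift of
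total squared length at most $4^d$. The ratio of the shifted Gaussian density
to the original one therefore has a mean square bounded by a constant. The
Schwarz inequality and Eq.~(\ref{second}) give
$\overline{|\av{m_B}_{{\rm free},f}|}\leq Cg\ell^{-\gamma}$. Inserting this
in Eq.~(\ref{boundary}) for the four values of $z$, we obtain
\begin{equation}\label{worst}
\overline{\sup_\tau|\av m_\tau|}\leq
C\left[g\ell^{-\gamma}+\frac\ell L+\frac Jh\,\frac{\ell^{d/2}}L\right]
\leq Cg\,L^{-\gamma/2}\;.
\end{equation}
The exponent previously known for this quantity is
$(4-d)/[2(8-d)]$~\cite{DHP,OON}. Equation~(\ref{worst}) raises it from $1/10$
to $1/4$ in three dimensions, and from $1/6$ to any number below $1/2$ in two.

\section{CONCLUSION}

An upper bound on the stiffness, together with the statistical symmetry of
Gaussian pinning, forces the mean-square translational order of a
three-dimensional vortex lattice to decay at least as fast as $1/L$. The
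predicted Bragg glass therefore has nearly the sharpest diffraction peaks that
any equilibrium phase of the model (\ref{H}) can have.

Our result is a bound in one direction. It does not prove that a phase with
power-law order exists, and so does not settle the stability question raised
in Ref.~\cite{HR}. Nor does it decide whether $\eta$ is strictly larger than
one, as the renormalization group predicts. It concerns the coarse-grained
model; for individual flux lines in a continuous random potential the tilt
symmetry used in Sec.~3 is only approximate, and a further argument would be
needed.

\begin{thebibliography}{99}
\bibitem{signed} Reference~\cite{DHP} also obtains the rate $L^{-(4-d)/2}$ for
the disorder average of the order parameter itself, with a boundary condition
fixed in advance. That average allows cancellations between samples ordered
with different phases, and does not bound the scattering intensity.
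\end{thebibliography}

\end{document}
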